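# Exponential operator growth in the discrete Sachdev-Ye-Kitaev model with finitely many couplings per site

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Sachdev-Ye-Kitaev (SYK) model whose real Gaussian couplings, of standard deviation $J$, are rounded to multiples of a step $d$. We prove that its infinite-temperature out-of-time-order correlation (OTOC) function grows exponentially when the mean number $\Delta$ of nonzero couplings per site is a sufficiently large constant. The growth rate lies between $\sqrt{2/3-\epsilon}$ and $\sqrt{1+\epsilon}$ in units of $4\sqrt\Delta$, and the growth lasts for times proportional to $\ln N$. For $\Delta<1/3$ the growth is absent. The change occurs at $(d/J)^2=24\ln N-4\ln\ln N+O(1)$, so the critical step diverges with the system size. If every site has the same number of couplings, no randomness is needed. Four couplings per Majorana fermion, with arbitrary signs, give a positive Lyapunov exponent and exponential decay of all few-body correlations in the large-girth limit.

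## I. Introduction

The SYK model [1] is a standard example of many-body quantum chaos. Proposals to build it in the laboratory [2] face one main difficulty: it has of order $N^4$ independent, continuously distributed couplings.

Cao, Zhou, Shi and Zhang [3] suggested rounding the couplings to multiples of a step $d$, which sets most of them to zero. By exact diagonalization for $N\le20$ they found SYK behavior below a critical step and a transition to an integrable phase above it. The critical step increased with $N$, and they expected it to approach a finite limit.

Sparse SYK models have since been studied widely [4]. Numerical work finds random-matrix level statistics with about $N$ terms [5], also for couplings $\pm1$ [6], and has examined how this behavior disappears [7]. The measured Lyapunov exponent depends only weakly on sparsity [8]. Prakash obtained the leading melonic structure in a single sparse Hamiltonian with couplings of equal magnitude [9]. Rigorous results include the universality of the free energy under sparsification [10], the free energy of the dense model [11], and *upper* bounds on operator growth [12–14]. We know of no proof of a positive Lyapunov exponent at a fixed number of couplings per site. This leaves the question: *does the simplified model remain chaotic as $N\to\infty$, and up to which step $d$?*

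In this work we answer this question for the OTOC at infinite temperature, with no expansion in the inverse connectivity. We first prove two-sided exponential bounds for the ensemble of Ref. [3] and locate its threshold. We then treat regular interaction patterns with arbitrary signs. For Majorana fermions our proof reaches exactly $N$ terms, the density identified numerically in Ref. [5].

We use the description of the OTOC as an operator size [15]. In solvable limits of SYK, the size, its time derivative and the Liouvillian form an $SL(2)$ algebra [16]. Our main step is to show that one relation of this algebra survives at finite connectivity as an operator inequality. The decay of correlations then follows by adapting the positive commutator method of Mourre and of Hunziker, Sigal and Soffer [17].

## II. Model Hamiltonian

The discrete model of Ref. [3] is

$$
\mathcal H=\frac{1}{(2N)^{3/2}}\sum_{ijkl}\tilde J_{ij,kl}\,c_i^\dagger c_j^\dagger c_kc_l-\mu\sum_ic_i^\dagger c_i,\qquad \tilde J=d\cdot\mathrm{round}(J_{ij,kl}/d).
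$$

The $J_{ij,kl}$ are real centered Gaussians of variance $J^2$. They are antisymmetric within each pair, symmetric under exchange of the pairs (as Hermiticity requires), and otherwise independent. We measure energy in units of $d/(2N)^{3/2}$. A coupling $\pm d$ on four distinct sites then contributes the term

$$
h_e=\pm4\,(c_i^\dagger c_j^\dagger c_kc_l+\mathrm{h.c.}).\tag{1}
$$

Each site carries $\nu=2$ Majorana operators, with $c=(\gamma_1+i\gamma_2)/2$ and $\gamma_\alpha^2=1$. We treat in parallel the Majorana model, with $\nu=1$ and $H=\sum_{i<j<k<l}(\tilde J_{ijkl}/d)\gamma_i\gamma_j\gamma_k\gamma_l$.

A coupling is nonzero with probability $p=\mathrm{erfc}(d/2\sqrt2J)$. The mean number of four-site terms containing a given site is

$$
\Delta=3\binom{N-1}{3}p\quad(\nu=2),\qquad \Delta=\binom{N-1}{3}p\quad(\nu=1).
$$

We choose $d=d(N)$ to keep $\Delta$ fixed. For $\nu=2$, the Gaussian tail formula gives

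$$
(d/J)^2=24\ln N-4\ln\ln N-4\ln(12\pi)-8\ln\Delta+o(1).\tag{2}
$$

For $\nu=1$ only the additive constant changes.

Let $\tau$ be the normalized trace and $O(t)=e^{iHt}Oe^{-iHt}$. We study the summed OTOC

$$
s_N(t)=\frac1{\nu N}\sum_{\alpha,\alpha'}\frac14\,\mathbb E\,\tau\big(\{\gamma_{\alpha'}(t),\gamma_\alpha\}^2\big).\tag{3}
$$

Each summand equals $(1-\mathcal O)/2$, where $\mathcal O$ is the normalized OTOC of Ref. [3] for that pair at infinite temperature. The chemical potential only rotates the two Majoranas of each site and leaves (3) unchanged, so we set $\mu=0$.

**Theorem 1.** *Let $\nu=1$ or $2$, and fix $\Delta>0$. The limit $s(t)=\lim_Ns_N(t)$ exists. There is $c=c(\Delta)>0$ such that, for large $N$,*

$$
|s_N(t)-s(t)|\le N^{-c}\qquad\text{for }|t|\le c\ln N.
$$

*(a) For each $\epsilon\in(0,2/3)$ there is $\Delta_0(\epsilon)$ such that, for $\Delta\ge\Delta_0$ and all $t$,*

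$$
\cosh(\lambda_-t)\le s(t)\le\cosh(\lambda_+t),\qquad \lambda_-=4\sqrt{(\tfrac23-\epsilon)\Delta},\quad\lambda_+=4\sqrt{(1+\epsilon)\Delta}.
$$

*(b) If $\Delta<1/3$, then $\limsup_N\sup_ts_N(t)\le\nu/(1-3\Delta)$.*

By Eq. (2), both behaviors occur within a window of width $O(1)$ in $(d/J)^2$.

For the second result we regard the terms as edges of a hypergraph on the sites. A hypergraph without cycles is a *hypertree*. It is $\Delta$-*regular* if each site lies in exactly $\Delta$ edges. The *size* of a Majorana monomial is its number of factors. The size of a normalized operator is the mean over its expansion in monomials. We write $\|O\|_2^2=\tau(O^\dagger O)$.

**Theorem 2.** *Place terms $h_e=\pm\gamma_i\gamma_j\gamma_k\gamma_l$, with arbitrary signs, on the infinite $\Delta$-regular hypertree with $\Delta\ge4$. Set*

$$
\kappa=\tfrac14\quad(\Delta=4),\qquad \kappa=\tfrac23(\Delta-1)-2\sqrt{(\Delta-1)/3}\quad(\Delta\ge5).
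$$

*(a) For every $\alpha$ and $t$, the size of $\gamma_\alpha(t)$ lies between $\cosh(4\sqrt\kappa\,t)$ and $\cosh(4\sqrt\Delta\,t)$.*

*(b) There is $\Gamma=\Gamma(\Delta)>0$ such that all traceless $O,O'$ composed of monomials of size at most $k$ obey*

$$
|\tau(O'^\dagger O(t))|\le2^ke^{-\Gamma|t|}\,\|O\|_2\|O'\|_2 .
$$

*(c) Suppose the ball of radius $R$ around the site of $\gamma_\alpha$ in a finite $\Delta$-regular hypergraph is a hypertree. Then the size and autocorrelation of $\gamma_\alpha(t)$ equal their hypertree values up to $Ce^{-R}$ for $|t|\le cR$, where $c,C$ depend only on $\Delta$.*

*Parts (b), (c) and the lower bound in (a) also hold for the complex terms (1), with arbitrary signs and pairings and $\kappa=\Delta/2$, once $\Delta$ exceeds an absolute constant.*

In a random regular hypergraph, all but $o(N)$ sites satisfy the condition in (c) with $R$ proportional to $\ln N$.

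## III. Operator size and its acceleration

### A. An exact identity

The monomials $\gamma_S$ are orthonormal for $\langle O,O'\rangle=\tau(O^\dagger O')$. We regard them as Fock states, with mode $\alpha$ occupied if $\alpha\in S$. Left multiplication by $\gamma_\alpha$ is then $a_\alpha^\dagger+a_\alpha$. Let $n_v$ count the occupied modes at site $v$, and let $n=\sum_vn_v$ be the size operator. For odd $O$ we have $\{O,\gamma_\alpha\}=2a_\alpha O$. Thus (3) is the mean size of an evolved Majorana operator.

Write $\mathcal L=\frac12[H,\cdot\,]$, so that $O(t)=e^{2it\mathcal L}O$. A quartic monomial anticommutes with $\gamma_S$ if it shares one or three modes with $S$, and commutes otherwise. Hence

$$
\mathcal L=D+D^\dagger,\qquad D=\sum_eD_e .
$$

Here $D_e$ is the part of left multiplication by $h_e$ that has three creators and one annihilator. Define

$$
A=i(D-D^\dagger),\qquad B=[D^\dagger,D].
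$$

Since $[n,D]=2D$, expectation values in an evolving operator obey

$$
\frac{d}{dt}\langle n\rangle=4\langle A\rangle,\qquad\frac{d^2}{dt^2}\langle n\rangle=16\langle B\rangle,\qquad [A,\mathcal L]=-2iB.\tag{4}
$$

For any site $v\in e$, write $h_e=\sum_{\alpha\text{ at }v}\gamma_\alpha k_{e\alpha}$. Each $k_{e\alpha}$ is a real cubic form with one factor from each of the other three sites. Let $X_{e\alpha}$ and $Y_{e\alpha}$ be the parts of left multiplication by $k_{e\alpha}$ with three and two annihilators, respectively. Since $k_{e\alpha}$ is anti-Hermitian, its other two parts are $-X_{e\alpha}^\dagger$ and $-Y_{e\alpha}^\dagger$. Therefore

$$
D_e=\sum_{\alpha\text{ at }v}\big(X_{e\alpha}^\dagger a_\alpha+Y_{e\alpha}^\dagger a_\alpha^\dagger\big).\tag{5}
$$

**Lemma 1.** *Suppose any two edges share at most one site. Put $X_\alpha=\sum_eX_{e\alpha}$ and $Y_\alpha=\sum_eY_{e\alpha}$, summed over the edges at the site of $\alpha$. Then*

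$$
B=\sum_eb_e-\sum_\alpha\big(X_\alpha^\dagger X_\alpha+Y_\alpha^\dagger Y_\alpha\big),\tag{6}
$$

$$
b_e=[D_e^\dagger,D_e]+\sum_{\alpha\text{ in }e}\big(X_{e\alpha}^\dagger X_{e\alpha}+Y_{e\alpha}^\dagger Y_{e\alpha}\big).
$$

*For $\nu=1$, $b_e=\sum_{v\in e}n_v$.*

*Proof.* Disjoint edges give commuting operators. Suppose $e\ne f$ meet at $v$, and use (5) at $v$ for both. The $X,Y$ of $e$, those of $f$, and the $a_\alpha$ at $v$ are odd operators on three disjoint sets of sites, so they anticommute. This gives

$$
[a_\alpha^\dagger X_{e\alpha},X_{f\beta}^\dagger a_\beta]=-\delta_{\alpha\beta}X_{f\alpha}^\dagger X_{e\alpha},\qquad
[a_\alpha Y_{e\alpha},Y_{f\beta}^\dagger a_\beta^\dagger]=-\delta_{\alpha\beta}Y_{f\alpha}^\dagger Y_{e\alpha}.
$$

The two mixed commutators vanish because $\{a_\alpha,a_\beta\}=0$. Summing over $e\ne f$ and completing the squares gives (6).

For $\nu=1$, let $m$ sites of $e$ be occupied. Then $[D_e^\dagger,D_e]=\mathbf 1_{m=1}-\mathbf 1_{m=3}$. The $X$ terms sum to $\mathbf 1_{m=3}+4\cdot\mathbf 1_{m=4}$, and the $Y$ terms to $2\cdot\mathbf 1_{m=2}+3\cdot\mathbf 1_{m=3}$. The total is $m$. ∎

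We need two properties of the terms. At each site $v\in e$,

$$
\langle k_{e\alpha},k_{e\beta}\rangle=\delta_{\alpha\beta},\qquad\sum_{\alpha\text{ at }v}X_{e\alpha}^\dagger X_{e\alpha}\le\frac13\sum_{u\in e\setminus v}n_u .\tag{7}
$$

For $\nu=1$ this is immediate, since $X^\dagger X$ is a product of three occupation numbers.

For $\nu=2$, use the orthonormal operators $\xi=\sqrt2c$ and $\xi^\dagger$. Then $h_e=\xi_vK+\xi_v^\dagger K'$, where $K$ and $K'$ are signed products of three such operators with complementary choices of daggers. The forms $(K+K')/\sqrt2$ and $i(K-K')/\sqrt2$ are the two $k_{e\alpha}$, so they are orthonormal. The annihilation parts of $\xi_u,\xi_u^\dagger$ are the orthogonal modes $(a_{u1}\pm ia_{u2})/\sqrt2$. The sum in (7) is thus a sum of two products of three occupation numbers, using each of the six modes once. Bounding each product by the mean of its factors proves (7).

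### B. Positivity on a hypertree

Orient a hypertree away from a root, or away from a point at infinity. Each edge then has one parent site and three children. Each site $v$ other than the root has one parent edge, whose parent site we call $\pi(v)$. At the root we set $\deg\pi(v)=0$.

**Lemma 2.** *For each $\eta\in(0,1)$ there is $C_\eta$ such that, on every locally finite hypertree and for $\nu=1,2$,*

$$
\sum_v\Big[(1-\eta)\deg v-\frac{1+\eta}3\deg\pi(v)-C_\eta\Big]n_v\le B\le\sum_v\big[(1+\eta)\deg v+C_\eta\big]n_v .
$$

*Proof.* Let $n_e^\downarrow$ count the occupied modes on the children of $e$, so that $\sum_en_e^\downarrow\le n$. Below, $C$ denotes absolute constants.

*The terms $b_e$.* Let $u$ be the parent of $e$, and let $P$ project on $n_e^\downarrow=0$. On the range of $P$, the operators $D_e^\dagger$, $X_{e\alpha}$ and $Y_{e\alpha}$ vanish, since each annihilates modes on at least two sites. There (5) and (7) also give $\|D_e\psi\|^2=\langle\psi,n_u\psi\rangle$.

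Thus $W=b_e-n_u$ satisfies $PWP=0$ and $\|W\|\le C$, and it annihilates states in which $e$ is empty. Hence

$$
|\langle\psi,W\psi\rangle|\le2C\|n_u^{1/2}\psi\|\,\|(1-P)\psi\|+C\|(1-P)\psi\|^2,
$$

so $\pm W\le\eta n_u+C_\eta n_e^\downarrow$. A site $u$ is the parent of $\deg u-1$ or $\deg u$ edges. Summing over $e$, we find that $\sum_eb_e$ lies between $\sum_v[(1\mp\eta)\deg v\mp C_\eta]n_v$. By (6), this proves the upper bound.

*The squares.* Split $X_\alpha=X_\alpha^\downarrow+X_\alpha^\uparrow$ into the contributions of the child edges and of the parent edge. Do the same for $Y_\alpha$.

If $e$ is the parent edge, $X_\alpha^\uparrow$ and $Y_\alpha^\uparrow$ annihilate states with $n_e^\downarrow=0$. Their squared moduli are therefore at most $Cn_e^\downarrow$. For the child edges, anticommutation gives

$$
Y_\alpha^{\downarrow\dagger}Y_\alpha^\downarrow\le\{Y_\alpha^{\downarrow\dagger},Y_\alpha^\downarrow\}=\sum_{e\text{ child}}\{Y_{e\alpha}^\dagger,Y_{e\alpha}\}\le C\sum_{e\text{ child}}n_e^\downarrow ,
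$$

because both $Y_{e\alpha}$ and $Y_{e\alpha}^\dagger$ contain an annihilator on a child. Finally, Cauchy–Schwarz and (7) give

$$
\sum_{\alpha\text{ at }u}X_\alpha^{\downarrow\dagger}X_\alpha^\downarrow\le\frac{\deg u}{3}\sum_{e\text{ child}}n_e^\downarrow .
$$

Insert these bounds into (6), using $X^\dagger X\le(1+\eta)X^{\downarrow\dagger}X^\downarrow+(1+1/\eta)X^{\uparrow\dagger}X^\uparrow$ and the same inequality for $Y$. ∎

On a regular hypertree of large degree, Lemma 2 gives $B\ge\Delta n/2$. For Majorana fermions a finer count reaches degree four.

**Lemma 3.** *For $\nu=1$ on the $\Delta$-regular hypertree with $\Delta\ge4$, we have $\kappa n\le B\le\Delta n$, with $\kappa$ as in Theorem 2.*

*Proof.* By Lemma 1, $B=\Delta n-\sum_v(X_v^\dagger X_v+Y_v^\dagger Y_v)$, which gives the upper bound.

Orient the hypertree away from a point at infinity. Let $m_{ev}$ count the occupied sites of $e\setminus v$. For a single edge, the operators $X^\dagger X$, $Y^\dagger Y$, $YY^\dagger$ and $XX^\dagger$ project on $m_{ev}=3,2,1$ and $0$, respectively.

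We have $Y_v^\dagger Y_v\le\{Y_v^\dagger,Y_v\}=\#\{e\ni v:m_{ev}\in\{1,2\}\}$. Moreover, $Y_v$ annihilates states in which no $m_{ev}$ equals 2. A parent edge with $m_{ev}=1$ therefore counts only if some child edge has $m_{ev}=2$. With $e_0$ the parent edge, this yields

$$
Y_v^\dagger Y_v\le\mathbf 1_{m_{e_0v}=2}+\sum_{e\text{ child}}m_{ev}\mathbf 1_{m_{ev}\le2}.\tag{8}
$$

Put $r=\sqrt{(\Delta-1)/3}\ge1$. Give the parent edge the weight $1+r$ and each child edge the weight $3r(1+r)$. The reciprocals of the weights sum to one, so Cauchy–Schwarz gives

$$
X_v^\dagger X_v\le(1+r)\mathbf 1_{m_{e_0v}=3}+3r(1+r)\sum_{e\text{ child}}\mathbf 1_{m_{ev}=3}.\tag{9}
$$

The right sides of (8) and (9) are diagonal. Charge each of their terms to its edge, and divide the charge of an edge equally among its occupied children. Let $i$ be the occupation of the parent and $j$ the number of occupied children. Edges with $j=0$ receive nothing. The others receive:

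| $(i,j)$ | $(0,1)$ | $(1,1)$ | $(0,2)$ | $(1,2)$ | $(0,3)$ | $(1,3)$ |
|---|---|---|---|---|---|---|
| from (8) | 1 | 3 | 3 | 4 | 3 | 0 |
| from (9) | 0 | 0 | 0 | $1+r$ | $3r(1+r)$ | $3(1+r)^2$ |
| share per child | 1 | 3 | $3/2$ | $(5+r)/2$ | $1+r+r^2$ | $(1+r)^2$ |

Every share is at most $(1+r)^2$. Thus $B\ge[\Delta-(1+r)^2]n$, which is the claim for $\Delta\ge5$.

For $\Delta=4$ we have $r=1$. A full edge, of type $(1,3)$, has charge 12. All other types have shares at most 3. Let $\rho_v=\#\{e\ni v:m_{ev}=3\}$, which commutes with $X_v^\dagger X_v$. On the subspace $\rho_v\ge2$ we replace (9) by

$$
X_v^\dagger X_v\le\{X_v^\dagger,X_v\}\le4\le2\rho_v .
$$

This raises no charge. It lowers the charge of a full edge with parent $v$ to 8.

If instead the parent $v$ of a full edge has $\rho_v=1$, then $v$ is occupied and its own parent edge is not full. Its share is thus at most 3, and we transfer $3/4$ from the full edge to $v$. Each site receives at most one such transfer. All shares are now at most $15/4$, so $B\ge n/4$. ∎

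## IV. Chaotic phase of the discrete model

Lemma 2 does not give $B\ge0$ for the random ensemble, because of rare sites of atypical degree. We first reduce the problem to an infinite random hypertree and then control those sites.

### A. The thermodynamic limit

Define

$$
C(w,v;t)=\frac1\nu\sum_{\alpha\text{ at }w}\big\langle\gamma_\alpha(t),n_v\gamma_\alpha(t)\big\rangle .
$$

The anticommutator formula shows that $C(w,v;t)=C(v,w;-t)\le\nu$. Also $s_N=\mathbb E\sum_vC(o,v;t)$ for any site $o$.

The probability that some coupling has modulus at least $2d$ is $O(N^{-22})$. Replacing such couplings by $\pm d$ changes $s_N$ by $O(N^{-21})$. We may therefore assume that every term, including those with repeated indices, has norm at most 8.

We use a Lieb-Robinson bound in path form, as in Ref. [13]. A *chain from $w$* is a sequence of distinct terms $e_1,\dots,e_\ell$ in which only $e_1$ contains $w$, and two terms intersect exactly when they are consecutive. Let $O$ be a Majorana operator at $w$, and let $O^F(t)$ be its evolution with a set $F$ of terms deleted. Then

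$$
\|O(t)-O^F(t)\|\le\sum_{\substack{\text{chains from }w\\ \text{with only }e_\ell\in F}}\frac{(16|t|)^\ell}{\ell!}.\tag{10}
$$

To see this, bound the left side by Duhamel's formula by $\sum_{e\in F}\big|\int_0^t\|[h_e,O^F(t')]\|dt'\big|$. If $w\in e$, the integrand is at most 16. Otherwise, add to $F$ all terms meeting $e$ and call the result $F'$. Then $O^{F'}$ commutes with $h_e$, so the integrand is at most $16\|O^F-O^{F'}\|$. Iteration gives (10).

Taking $F$ to be the terms containing $v\ne w$ shows that $C(w,v;t)$ is at most $\nu$ times the right side of (10). On a hypertree only the shortest path contributes, so

$$
C(w,v;t)\le\nu\,(16|t|)^\ell/\ell!,\qquad\ell=\mathrm{dist}(w,v).\tag{11}
$$

Now keep only the terms containing a site at distance less than $R$ from $o$. Let $V_R$ count the sites at distance at most $R$. Let $\zeta_R$ be the sum of $(16|t|)^\ell/\ell!$ over chains from $o$ longer than $R$. Splitting $n$ into its parts inside and outside the ball, we see that the truncation changes the size by at most

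$$
2\nu V_R\min(2,\zeta_R)+4\nu\zeta_R.\tag{12}
$$

Independence of the terms gives $\mathbb E\zeta_R\le\sum_{\ell>R}(K|t|)^\ell/\ell!$ for some $K=K(\Delta)$. Comparison with a branching process gives $\mathbb EV_R^2\le K^{2R}$. By Cauchy–Schwarz, the mean of (12) is $O(e^{-R})$ for $|t|\le c_1R$, if $c_1$ is small.

Let $\mathcal T$ be the hypertree rooted at $o$ in which each site has an independent Poisson($\Delta$) number of child edges. Their signs and pairings are independent and uniform. The same estimates hold on $\mathcal T$. In particular, the dynamics of its truncations converge almost surely in norm. Define

$$
s(t)=\mathbb E\sum_{v\in\mathcal T}C(o,v;t).
$$

Explore the finite model outward from $o$. While $V$ sites have been found, the next site has probability $O(V/N)$ of meeting a cycle, a term with repeated indices, or a discrepancy between the binomial and Poisson laws. So, after enlarging $K$, the two balls of radius $R$ can be coupled to agree except with probability $K^R/N$. Consequently,

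$$
|s_N(t)-s(t)|=O\big(e^{-R}+K^{2R}N^{-1/2}\big)\qquad(|t|\le c_1R).
$$

Choosing $R$ to be a small multiple of $\ln N$ proves the first assertion of Theorem 1.

For part (b), the size is at most $\nu$ times the number of sites in the component of $o$. The expected number of paths of length $\ell$ from $o$ with distinct edges is at most $(3\Delta+O(1/N))^\ell$. Summing over $\ell$ proves (b).

For a regular hypergraph, the bounds on $V_R$ and on the number of chains are deterministic. Equations (10) and (12) then prove Theorem 2(c).

### B. Sites of atypical degree

Call $v$ *good* if $v$ and all its neighbors have degree within $\eta\Delta$ of $\Delta$. Set $\beta_v=0$ at good sites. At the other sites set

$$
\beta_v=C_\eta+\Delta+2\max\{\deg u:\mathrm{dist}(u,v)\le1\}.
$$

Choose $\eta$ small in terms of $\epsilon$, and then $\Delta$ large. Lemma 2 gives

$$
\kappa_-n-\sum_v\beta_vn_v\le B\le\kappa_+n+\sum_v\beta_vn_v,\tag{13}
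$$

where $\kappa_-=(\frac23-\frac\epsilon2)\Delta$ and $\kappa_+=(1+\frac\epsilon2)\Delta$.

Apply (4) and (13) on the finite truncations of $\mathcal T$, and average. By (11), all sums over sites are dominated by an integrable random variable, uniformly in the truncation and locally uniformly in $t$. We may thus remove the truncation. It follows that $s'$ is locally Lipschitz, $s(0)=1$, $s'(0)=0$, and almost everywhere

$$
\kappa_-s-\mathcal E\le\frac{s''}{16}\le\kappa_+s+\mathcal E,\qquad\mathcal E(t)=\mathbb E\sum_v\beta_vC(o,v;t).\tag{14}
$$

The function $s$ is even, because the signs are symmetric. Also $s\ge1$, because an odd operator has size at least one. We take $t\ge0$ from now on.

Atypical sites are rare, but the growing operator might concentrate on them. The next lemma excludes this.

**Lemma 4.** *Let $y(t)=\int_0^t\sqrt{s(t')}\,dt'$. Then $\mathcal E(t)\le\delta\,(1+y(t))^2$, where $\delta=\delta(\eta,\Delta)\to0$ as $\Delta\to\infty$.*

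*Proof.* Being a local limit of finite hypergraphs, $\mathcal T$ satisfies the mass transport principle [18]. This states that $\mathbb E\sum_vf(o,v)=\mathbb E\sum_wf(w,o)$ for every nonnegative isomorphism-invariant function $f$ of the marked hypergraph and two sites. Hence

$$
\mathcal E(t)=\mathbb E\big[\beta_o\,\sigma_o(t)^2\big],\qquad\sigma_u(t)^2=\sum_wC(w,u;t)=\sum_wC(u,w;-t).
$$

Let $F$ consist of the edges containing $o$ or a neighbor of $o$. It determines $\beta_o$. After $F$ is deleted, $o$ and its neighbors are isolated. Every other site of an edge in $F$ becomes the root of a copy of $\mathcal T$ independent of $F$. Using a superscript for the system without $F$, we have $\sigma_o^F=1$ and

$$
\mathbb E\big[\sigma_u^F(t)^2\,\big|\,F\big]\le s(t)\qquad\text{for all }u\in e\in F.\tag{15}
$$

The term $h_e$ has norm at most 4 and commutes with monomials that avoid $e$. Thus $\|[h_e,O]\|_2\le8\sum_{u\in e}\|n_u^{1/2}O\|_2$. Duhamel's formula gives

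$$
\|n_o^{1/2}\gamma_\alpha(t)\|_2\le\|n_o^{1/2}\gamma_\alpha^F(t)\|_2+8\sqrt\nu\sum_{e\in F}\sum_{u\in e}\int_0^t\|n_u^{1/2}\gamma^F_\alpha(t')\|_2\,dt' .
$$

Take the $\ell^2$ norm over all modes $\alpha$, and then the $L^2$ norm conditional on $F$. Minkowski's inequality and (15) yield

$$
\mathbb E\big[\sigma_o(t)^2\,\big|\,F\big]\le\big(1+46|F|\,y(t)\big)^2 .
$$

The claim holds with $\delta=\mathbb E[\beta_o(1+46|F|)^2]$. The moments of $\beta_o$ and $|F|$ grow polynomially in $\Delta$. The probability that $o$ is not good is exponentially small in $\Delta$, by the Poisson tail bound. Cauchy–Schwarz gives $\delta\to0$. ∎

### C. Exponential growth

We now prove Theorem 1(a). Take $\Delta$ so large that $9\delta\le\epsilon\Delta/2$ and $\lambda_->\sqrt2$. Let $t_*$ be the supremum of the times up to which $y\le2\sqrt s$. By continuity, $t_*>0$.

Up to time $t_*$, Lemma 4 gives $\mathcal E\le9\delta s$. Equation (14) then becomes

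$$
\lambda_-^2s\le s''\le\lambda_+^2s .
$$

The Wronskian $s'\cosh\lambda_-t-\lambda_-s\sinh\lambda_-t$ starts at zero and is nondecreasing. So $s/\cosh\lambda_-t$ is nondecreasing. Likewise, $s/\cosh\lambda_+t$ is nonincreasing. The first fact implies, for $t\le t_*$,

$$
y(t)\le\sqrt{s(t)}\int_0^t\sqrt{\frac{\cosh\lambda_-t'}{\cosh\lambda_-t}}\,dt'\le\frac{2\sqrt2}{\lambda_-}\sqrt{s(t)}<2\sqrt{s(t)} .
$$

The strict inequality rules out a finite $t_*$. Both monotonicity statements therefore hold at all times, and Theorem 1 follows. ∎

## V. Regular interactions and relaxation

We finally prove Theorem 2(a) and (b). Work in the orthogonal complement of the identity, where $n\ge1$. Lemmas 2 and 3 give $B\ge\kappa n$. Below, $K$ depends only on $\Delta$.

### A. Domains and growth

Suppose $M=\sum_Z M_Z$, where $M_Z$ acts on a finite set $Z$ of sites, and both $M_Z$ and $M_Z^\dagger$ annihilate states in which $Z$ is empty. Cauchy–Schwarz gives

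$$
|\langle\phi,M\psi\rangle|\le|||M|||\;\|n^{1/2}\phi\|\,\|n^{1/2}\psi\|,\qquad|||M|||=\sup_v\sum_{Z\ni v}\|M_Z\| .
$$

This applies to $\mathcal L$, to $A$, and to the nested commutators $M_j=\mathrm{ad}_A^j\mathcal L$. The terms of $M_j$ involve at most $3j+4$ sites. Counting the edges that meet them gives

$$
|||M_{j+1}|||\le2\Delta(3j+8)\,\max_e\|D_e-D_e^\dagger\|\;|||M_j||| .
$$

Hence

$$
|\langle\psi,M_j\psi\rangle|\le K^{j+1}j!\,\langle\psi,n\psi\rangle .\tag{16}
$$

Since $\mathcal L$ and $A$ change $n$ by $\pm2$, they are bounded relative to $n$. If $\Pi_k$ projects on sizes at most $k$, then

$$
\|A^j\Pi_k\|\le K^jk(k+2)\cdots(k+2j-2),\tag{17}
$$

and the same holds for $\mathcal L$. Local operators are thus analytic vectors, and $A$ and $\mathcal L$ are essentially self-adjoint on them by Nelson's theorem. The group $e^{2it\mathcal L}$ is the Heisenberg evolution.

We also have $|\langle[n^4,A]\rangle|\le2K\langle n^4\rangle$. Apply Gronwall's inequality to the group generated by $\Pi_kA\Pi_k$ and let $k\to\infty$. This gives

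$$
\|n^2e^{ixA}\psi\|\le e^{K|x|}\|n^2\psi\|,\tag{18}
$$

and likewise for $\mathcal L$. Both groups therefore act on $\mathcal D=\mathrm{Dom}(n^2)$ with its graph norm. They are weakly continuous there, and hence strongly continuous. The commutator identities extend to $\mathcal D$ as quadratic forms, by (16).

In particular, (4) holds for $\gamma_\alpha(t)$, with $\langle n\rangle=1$ and $\langle A\rangle=0$ at $t=0$. The bounds on $B$ and the Wronskian argument of Sec. IV C prove part (a).

### B. Decay of correlations

Fix $\theta>0$ with $K\theta\le1/4$ and $2K^4\theta^2\le\kappa$. For real $a$, put $T=\tanh\theta(A-a)$ and $G=\mathrm{sech}\,\theta(A-a)$. We claim that

$$
-4\,\mathrm{Im}\langle T\psi,\mathcal L\psi\rangle\ge2\theta\kappa\,\|G\psi\|^2\qquad(\psi\in\mathcal D).\tag{19}
$$

Both sides are continuous on $\mathcal D$. By (18), $e^{-\varepsilon A^2}\psi\to\psi$ in $\mathcal D$ as $\varepsilon\to0$. It therefore suffices to prove (19) for these smoothed vectors.

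For such a vector, put $\phi=G\psi$. The function $e^{zx-\varepsilon x^2}\mathrm{sech}\,\theta(x-a)$ is analytic in $|\mathrm{Im}\,x|<\pi/2\theta$. Its Fourier transform thus decays exponentially at rate at least $1/\theta>K$, locally uniformly in $z$. By (18), $e^{zA}\phi$ is an entire function of $z$ with values in $\mathcal D$. Consequently, for $|z|<1/K$,

$$
\Phi(z)=\langle e^{-\bar zA}\phi,\mathcal Le^{zA}\phi\rangle=\sum_{j\ge0}\frac{(-z)^j}{j!}\langle\phi,M_j\phi\rangle .
$$

Substitute $\psi=\cosh\theta(A-a)\,\phi$ and $T\psi=\sinh\theta(A-a)\,\phi$. The left side of (19) becomes $\mathrm{Im}[\Phi(\theta)-\Phi(-\theta)]$. Only odd $j$ contribute, and $M_1=-2iB$. By (16), this quantity is at least

$$
4\theta\langle\phi,B\phi\rangle-4K^4\theta^3\langle\phi,n\phi\rangle\ge2\theta\kappa\langle\phi,n\phi\rangle\ge2\theta\kappa\|\phi\|^2 .
$$

This proves (19).

Now let $\psi_t=O(t)$, with $O$ as in Theorem 2(b). The left side of (19) is the time derivative of $\langle\psi_t,T\psi_t\rangle$. Moving the center to $a+2\kappa t$ subtracts exactly $2\theta\kappa\|G\psi_t\|^2$. Hence $\langle\psi_t,\tanh\theta(A-a-2\kappa t)\psi_t\rangle$ is nondecreasing. Since $1-\tanh x=2/(1+e^{2x})$, for $t\ge0$ we obtain

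$$
\big\langle\psi_t,\big(e^{2\theta a}+e^{2\theta(A-2\kappa t)}\big)^{-1}\psi_t\big\rangle\le\big\langle O,\big(e^{2\theta a}+e^{2\theta A}\big)^{-1}O\big\rangle\le\|e^{-\theta A}O\|_2^2 .
$$

Let $a\to-\infty$. Monotone convergence gives

$$
\|e^{-\theta A}O(t)\|_2\le e^{-2\theta\kappa t}\|e^{-\theta A}O\|_2 .
$$

By (17), $\|e^{\pm\theta A}\Pi_k\|\le(1-2K\theta)^{-k/2}\le2^{k/2}$. Writing

$$
\langle O',O(t)\rangle=\langle e^{\theta A}O',e^{-\theta A}O(t)\rangle
$$

proves part (b) with $\Gamma=2\theta\kappa$. Negative times follow by exchanging $O$ and $O'$. ∎

Operators of finite size are dense, and their correlation functions are integrable in time. The Liouvillian therefore has purely absolutely continuous spectrum on traceless operators. In particular, no traceless operator of finite norm $\|\cdot\|_2$ is conserved, so the model has no quasi-local integrals of motion.

## VI. Summary and Discussion

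We have proved that the discrete SYK model has a phase with exponential growth of the OTOC, and that this phase needs only a bounded mean number of couplings per site. The growth disappears within a window of width $O(1)$ around $(d/J)^2=24\ln N-4\ln\ln N$. As measured by the OTOC, the critical step grows like $J\sqrt{24\ln N}$. This is consistent with the upward drift seen in Ref. [3], but not with the finite limit expected there.

The bounds on the growth rate are fairly tight. For Majorana fermions, $4\sqrt\Delta$ is the coupling constant of the dense model with the same second moment. In this unit, Theorem 1 confines the rate at large fixed $\Delta$ to about $0.82$–$1$. The dense value at infinite temperature, known numerically, is about $0.88$ [19]. This gives a rigorous form of the weak dependence on sparsity reported in Ref. [8].

For quantum simulation, Theorem 2 shows that neither random magnitudes nor random signs are required. On a 4-regular hypergraph of logarithmic girth, $N$ Majorana fermions with $N$ equal couplings already grow an operator to a power of $N$ in time $O(\ln N)$.

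Several questions remain open. Our results concern infinite temperature. They do not address level statistics, or growth all the way to size of order $N$. We have not computed $\Delta_0$, and we do not know whether the interval $1/3\le\Delta<\Delta_0$ contains a single sharp transition.
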